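# The topology of the space of rational curves on a Fano manifold

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

A Fano manifold is a compact complex manifold with ample anticanonical bundle. Any two of its points lie on a rational curve, and such curves tend to move in large families. Our reference for their deformation theory is [Ko].

We compare these families with spaces of continuous maps. Let $X$ be a Fano manifold with $b_2=1$, let $x\in X$ be a very general point, and let $\beta\in H_2(X;\mathbf Z)$. An asterisk denotes the condition $f(0)=x$. We say that *Segal's theorem holds for $X$* if, for each $i$, the inclusion
$$\mathrm{Hol}^*_\beta(S^2,X)\to \mathrm{Map}^*_\beta(S^2,X)$$
is $i$-connected for all $\beta$ of sufficiently large degree. We shall prove that

*Segal's theorem holds for $X$ if and only if $X$ has exactly one family of free rational curves in each class of sufficiently large degree.*

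Equivalently, if the theorem holds for $\pi_0$, then it holds for all homotopy groups. A uniruled compact Kähler manifold with $b_2=1$ is Fano, so the criterion covers all Kähler targets with $b_2=1$.

Segal [Se] treated $\mathbf CP^n$. His theorem was extended to flag manifolds [BHMM], to toric varieties by Guest [Gu], and to other almost homogeneous varieties [BHM]. Guest pointed out that Morse theory suggests such a result for many more Kähler manifolds. For Fano manifolds the question is now called the Cohen–Jones–Segal conjecture ([CJS], [Ta]). Later results in fixed degree, such as [BS], [DT] and [DLTT], depend on explicit descriptions of the target.

Beraldo [Be] has proved the statement *after stabilization* for every rationally connected variety, and we shall use his theorem. It gives no information in a fixed degree, where the statement can be false: covers of the six lines through a point of a cubic threefold form extra components. Our result says that such components are the only obstruction. Their absence is a question of the kind studied in geometric Manin's conjecture [LT]. For example, we find that Segal's theorem holds for the moduli space of rank two bundles of odd determinant on a curve exactly when the genus is odd.

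In the toric case a curve is a configuration of labelled points, and its degree is lowered by removing a point. Here we must instead split off a free bubble, continuously in families. The difficulty is that degenerate curves generally have non-free components. We overcome it with two observations.

- Spaces of rational curves are weighted cones of very small volume. Integrality of the Hilbert series then forces them to contain cyclic covers in their closure.
- A suitable cyclic cover of a bad degeneration deforms to a good one.

This gives a form of the movable bend-and-break property of [BLRT]. Lefschetz's theorem then converts it into homotopical stability.

Several tools are borrowed. The cones of §2 are analogues of the Zastava spaces of [FM]. Gluing by sprays comes from Oka theory [Gr], and the local model in §3 follows the idea of the Grinberg–Kazhdan theorem [Dr]. Estimates related to Lemma 3.1 appear in [LRT]. We do not obtain an explicit stable range, and we do not treat $b_2>1$.

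Section 2 contains preliminaries. In §3 we show that families of small codimension are very free, and in §4 we prove the breaking theorem. The main theorem is proved in §5, apart from a statement about $\pi_0$ which is left to the Appendix. Examples are given in §6.

## §2. Curves, polynomials and gluing

Let $n=\dim X$. The *degree* of a curve is its intersection with $-K_X$. "Very general" means generic over a countable field of definition of the data at hand. Any two very general points are conjugate under $\mathrm{Aut}\,\mathbf C$.

Every rational curve through $x$ is free. So the space $M_d(x)$ of based curves of degree $d$ is smooth of pure dimension $d$. The *defect* of an irreducible family $W\subset M_d(x)$ is $d-\dim W$. We write $V_f=f^*T_X$, and call $f$ *$m$-free* if $V_f(-m)$ is nef.

For an effective divisor $D$ on $\mathbf P^1$ and a morphism $j:D\to X$, let $H(j)$ be the space of $(\deg D)$-free curves with $f|_D=j$. It is smooth, and evaluation at a point outside $D$ is a smooth morphism. Attach a free curve $B$, the *bubble*, to some $f\in H(j)$ at a point outside $D$. The resulting nodal curve is unobstructed relative to $D$, so it can be smoothed into a component $T$ of $H(j)$. We then say that $T$ *sheds* $B$.

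**Quasimaps.** Embed $X$ in $\mathbf P^N$ by $-hK_X$. A *quasimap* is a non-zero polynomial $p(z)$ with values in the affine cone over $X$. Write $p=Qp'$ with $p'$ nowhere zero. The curve $[p']$ is the *main part*, and the roots of $Q$ are the *base points*. A drop in $\deg p$ counts as a base point at $\infty$. In a limit of curves, each base point carries a tree of bubbles whose projective degree is its multiplicity.

Curves of degree one are not free, so they sweep out a closed set missing $x$. Let $Z_d(x)$ consist of the quasimaps of degree at most $hd$ such that:

- $p(0)$ is a fixed lift of $x$;
- each finite base point has multiplicity divisible by $h$;
- this multiplicity exceeds $h$ unless the main part sends the point into that closed set.

By the description of limits, $Z_d(x)$ is closed. It contains $M_d(x)$, and it is a cone under $p(z)\mapsto p(tz)$, with weights $1,\dots,hd$. A *stratification* of a subcone will be a finite partition into smooth irreducible cones on which the splitting type of the main part and the multiplicities of the base points are constant.

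If the main part has degree $d'$ and $\deg Q=hd''$, then at most $d''/2$ base points can move while the main part is fixed. This proves:

**Lemma 2.1.** *The general main parts of an irreducible subvariety of $Z_d(x)$ of dimension at least $d-c$ have degree at least $d-2c$, and they form a family of defect at most $c$.* ∎

We use Lefschetz's theorem in the following form [GM, II.1.2]. Let $\mathcal M$ be smooth and connected, let $\pi:\mathcal M\to\mathbf P^\ell$ be algebraic with finite fibres, and let $L$ be a linear subspace of codimension $c$. Then the preimage of a small tube around $L$ includes into $\mathcal M$ by a $(\dim\mathcal M-c)$-connected map. For generic $L$ the tube may be replaced by $L$.

Let $\pi:Z_d(x)\to\mathbf C^\ell$ be the finite map which raises the coefficients to powers of a common weight. Consider an irreducible family $\mathcal M$ of quasimaps, up to scalars, with fixed very general values $x_j$ at distinct points $z_1,\dots,z_k$. Suppose that $p_j(z)=p(z_j+z)$ lies in $Z_d(x_j)$, and that $\dim\mathcal M=\sum a_j+i$ with $a_j\ge1$ and $i\ge0$.

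Stratify the closed cone generated by the $p_j$. Choose generic linear maps $\Lambda_j:\mathbf C^\ell\to\mathbf C^{a_j}$ and generic vectors $c_j$, and put
$$\mathcal M_t=\{p\mid \Lambda_j\pi(p_j)=c_j/t\ \text{ for all } j\}.$$
For small $t\neq0$ this is non-empty of dimension $i$. If $\mathcal M$ is smooth, its inclusion is $i$-connected.

Along a sequence with $t\to0$, each $p_j$ tends to infinity. After rescaling and passing to a subsequence, it converges to a point $\bar p_j$ other than the vertex. We call these limits *leaves*.

**Lemma 2.2.** *Let $d_j',d_j''$ be the degrees attached to $\bar p_j$ as above, and put $\epsilon_j=d'_j+d_j''-a_j$. Then $0\le d_j''\le2\epsilon_j$ and $\sum\epsilon_j\le d-\sum a_j$. The main parts in the stratum of $\bar p_j$ form a family of defect at most $\epsilon_j$.*

*Proof.* The point $\pi(\bar p_j)$ lies in the generic subspace $L_j=\Lambda_j^{-1}(\mathbf Cc_j)$, of codimension $a_j-1$. So its stratum has dimension at least $a_j$. That dimension exceeds the dimension of the family of main parts by at most $d_j''/2$. This gives the first and last assertions.

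For the second, a general linear form in $p$ has $h(d_j'+d_j'')$ zeros tending to $z_j$, and it has at most $hd$ zeros in all. ∎

**Sprays.** Let $f$ be a rational curve in a projective manifold. Cut $\mathbf P^1$ along a union $\Gamma$ of circles into two regions $A,A'$. A *spray* on $A$ is a holomorphic map $\Phi(z,\xi)$, with $\xi$ in a ball, such that $\Phi(z,0)=f(z)$ and $\partial_\xi\Phi$ is onto along $\Gamma$. Sprays $\Phi,\Psi$ on $A,A'$ generate, by their derivatives, a subsheaf $V'\subset V_f$.

**Lemma 2.3.** *Suppose that $V'$ is nef. If $\Phi',\Psi'$ are close to $\Phi,\Psi$ near $\Gamma$, then*
$$\Phi'(z,\xi(z))=\Psi'(z,\eta(z))\qquad(z\in\Gamma)$$
*has a small solution with $\xi,\eta$ holomorphic on $A,A'$. The solution depends holomorphically on $\Phi',\Psi'$ and continuously on all the data near $\Gamma$. It is zero if zero is a solution.*

*If $\Phi',\Psi'$ extend over $A,A'$, the result is a rational curve on which they generate a nef sheaf.*

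*Proof.* Use the Hilbert spaces of holomorphic functions with boundary values of Sobolev class $W^{1,2}$. The linearized equation is the Čech differential of $V'$, so it is onto. Apply the implicit function theorem on the orthogonal complement of its kernel.

Nefness means that the linearization remains onto when $\eta$ is required to vanish at a point. This is an open condition. ∎

We use two kinds of spray. For the first, choose homogeneous vector fields of some degree $\kappa+1\geq 2$ which span the tangent space of the cone away from its vertex. Let $S(v,\xi)$ be the composite of their flows. For a cone-valued function $p=Qp'$ and a scalar function $\Omega$, the *cone spray* is
$$[S(p,\Omega\xi)]=[S(p',Q^\kappa\Omega\xi)].$$
It generates $Q^\kappa\Omega V_f$, and it preserves jets along $\Omega=0$. It is also defined for all cone-valued functions near $p$, whether or not they have base points.

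The second kind comes from a holomorphic family of curves $g_b$.

**Lemma 2.4.** *(i) Suppose that $g_0$ is $c$-free and that $\partial_bg_b$ at $b=0$ spans a subspace of codimension at most $c$ in $H^0(V_{g_0})$. Then at each point some maximal minor of $\partial_bg_b$ vanishes to order at most $c$.*

*(ii) Suppose that such a minor exists at $z=0$. Then any germ $g\equiv g_0 \bmod z^{2c+2}$ has the form $g_{\xi(z)}(z)$, where $\xi=O(z^2)$ depends continuously on $g$. Along $g$, the derivatives $\partial_b$ generate a sheaf containing $z^cV_g$.*

*Proof.* (i) The sections cannot all vanish in a quotient line bundle, since that would impose at least $c+1$ conditions. So they generate a nef subsheaf of full rank. Comparing $h^0$ shows that its colength is at most $c$.

(ii) This is Tougeron's implicit function theorem. Keep only $n$ parameters, with Jacobian matrix $J$ and determinant $\delta$, and put $\xi=\delta\zeta$. The equation becomes $\zeta+O(\zeta^2)=\mathrm{adj}(J)(g-g_0)/\delta^2$, which is solvable. Along the solution the Jacobian is $J(1+O(\zeta))$. ∎

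A *degeneration* is a holomorphic family of quasimaps $p(z;b,\tau)$ with two properties. It has no base points when a certain monomial in $\tau$ is non-zero. For $\tau=0$, the multiplicities of its base points are independent of $b$. Let $g_b$ be the main part for $\tau=0$. The *centres* are $\infty$ and the base points for $b=\tau=0$.

The next lemma lets us move the main part while carrying along the unknown bubbles at the centres.

**Lemma 2.5.** *Let $g^s$, $0\le s\le1$, be a path of free curves starting at $g_0$, and possibly ending with a free bubble. Suppose that, near some distinct points away from the node,*
$$g^s(z)=g_{\xi_s(z)}(\varphi_s(z)).$$
*Here $\varphi_s$ is a local isomorphism taking these points to the centres, $\xi_s$ vanishes there to second order, $\varphi_0=\mathrm{id}$ and $\xi_0=0$. Let $V'_s$ be generated by $\partial_b$ near these points and equal to $V_{g^s}$ elsewhere. Suppose that it is nef on the main component.*

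*Then, for small $(b,\tau)$ with non-zero monomial, there is a path of curves starting at $[p(z;b,\tau)]$ which has the form*
$$[p(\varphi_s(z);\,b+\xi_s(z)+\xi(z),\,\tau)]$$
*on small discs about these points and is close to $g^s$ elsewhere. It depends holomorphically on $(b,\tau)$, and $\varphi_s$ may be perturbed slightly. If $V_s'$ remains nef after twisting down by these points, $\xi$ may be taken to vanish at them.*

*Proof.* Let $A$ be the union of the discs. On their boundaries $\xi_s$ is much smaller than the radius, so no base points occur there. The displayed formula is therefore a small perturbation of a spray for $g^s$.

On $A'$ use the spray given by all deformations of $g^s$ with the same source. At $s=0$, shift $\eta$ so that this spray reproduces the given curve, and switch the shift off as $s$ increases. Now apply Lemma 2.3. ∎

## §3. Families of small defect

Let $n'$ be the least dimension of a subvariety swept out by families of bounded defect and arbitrarily large degree. Our aim is to show that $n'=n$ when families of free curves are unique.

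Call a based curve *$u$-flat* if its Taylor coefficients of orders $1,\dots,u$ vanish at $0$. We may always enlarge a family so that it is invariant under the stabilizer of $0$ in $PGL_2$. We use two facts about invariant families.

(F1) If $W$ has defect at most $c$ and its $u$-jets form a set of dimension at most $\rho$, then the main parts in its closure include a $u$-flat family of defect at most $c+\rho$ and degree at least $d-2(c+\rho)$. Indeed, the jet map is a homogeneous morphism on the cone $\overline W$. Its zero fibre therefore has codimension at most $\rho$, and Lemma 2.1 applies.

(F2) A $u$-flat family which sweeps out a variety of dimension $n''$ has defect at least $n''u$. Indeed, its tangent space lies in $H^0(V_f(-u-1))$ and generates a sheaf of rank $n''$.

**Lemma 3.1.** *Given $c$ and $m$, the general member $f$ of any family of defect at most $c$ and large degree has at least $n'$ summands of degree at least $m$ in $V_f$.*

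*Proof.* Otherwise the $u$-jets have dimension at most $(n'-1)u+nm$. Take $u>c+nm$. Then (F1) gives flat families of unbounded degree and defect less than $n'u$. By (F2) this contradicts the definition of $n'$. ∎

**Lemma 3.2.** *There is a single $n'$-dimensional subvariety $Y_0$ which is swept out by families of bounded defect and arbitrarily large degree.*

*Proof.* Take a family of defect at most $c$ and very large degree $d$, sweeping out an $n'$-dimensional $Y_0$. Fix a large constant $k_1$. Prescribe the values of the curves at $k=\lfloor d/k_1\rfloor$ very general points, and apply Lemma 2.2 with $a_j=k_1-n-1$.

Some $\epsilon_j$ is at most $n+2$. We obtain a family in $Y_0$ of degree about $k_1$ and defect at most $n+2$. It is based at a smooth point $x_j$ of $Y_0$ which is very general in $X$.

Apply (F1) with $u=n+3$ and $\rho=n'u$. The resulting flat family has defect less than $(n'+1)u$, and it still sweeps out $Y_0$ if $k_1$ is large. By (F2), a component of the variety of all $u$-flat curves which contains it also sweeps out $Y_0$.

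For given $x_j$, only finitely many such components have degree bounded in terms of $k_1$. Conjugating $x_j$ to $x$, we get the same $Y_0$ for infinitely many $d$. ∎

Let $Y$ be a resolution of the normalization of $Y_0$, taking $Y=X$ if $n'=n$. Since $Y_0$ contains a very general point, $Y$ is a fibre of a smooth family $\mathcal Y$ with a map to $X$ which is étale at the general point of $Y$. The ramification divisor restricts to an effective divisor $E\sim K_Y-K_X|_Y$, which contains every exceptional divisor.

Embed $Y$ by a divisor $-h'K_X-E'$, with $E'$ effective and exceptional. Degrees and defects are still measured in $X$.

**Lemma 3.3.** *Given $c$ and $m$, consider a family on $Y$, based at a very general point, of defect at most $c$ and large degree. Its general member $f$ satisfies $E\cdot f\le c$ and is $m$-free on $Y$.*

*Proof.* The dimension of the family is at most $-K_Y\cdot f=d-E\cdot f$. So $f^*T_Y\subset V_f$ has degree at least $d-c$. By Lemma 3.1, its subsheaves of rank $n'-1$ have degree at most $d-c-m$. Hence its quotient line bundles have degree at least $m$. ∎

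In particular, $Y$ is rationally connected. We next produce a bubble away from prescribed points.

**Proposition 3.4.** *For each $m$ there is a number $\nu$ with the following property. Let $m'$ be given. Let $T$ be a component of $H(j)$, formed on $Y$, with $\deg D\le m$, $E\cdot f\le m$, and degree large in terms of $m,m'$. For general $u\in \mathbf P^1$ there is a degeneration $p(z;b,\tau)$, with $\tau\in\mathbf C$, which lies in $T$ for $\tau\ne0$ and satisfies:*

1. *For $\tau=0$, the base points have total multiplicity at most $\nu$. The main part is $m'$-free and is not contained in $E$.*
2. *$p(u;b,\tau)=\tau^{\mu_0}\hat y(b)$, where $1\le\mu_0\le\nu$ and $\hat y$ lifts a submersion $y(b)$ to $Y$.*
3. *For $\tau\neq0$, the curves avoid $E$ on a fixed disc about $u$.*

*Proof.* Choose the coordinate so that $\infty\notin D$, and take very general $y_0,y_1\in Y$. By Lemma 3.3, the members of $T$ with $f(\infty)=y_0$ and $f(u)=y_1$ form a non-empty set of bounded defect. Represent a component of this set by polynomials $p$ of degree $e$ with a fixed leading coefficient.

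Let $\mathcal C$ be the normalization of the closure of the set of pairs $(\lambda^ep(z/\lambda),\lambda)$. On this cone define
$$p(\lambda u)=\mu\,\hat y_1,\qquad \Delta=\lambda\prod(\lambda u-w_i),$$
where the $w_i$ are the points of $f^*E$. The function $\mu$ has weight $e$, and $\Delta$ has weight at most $m+1$. The function $\Delta$ is regular, because the $w_i$ are roots of a monic polynomial with regular coefficients.

Let $(p_0,\lambda_0)$ be a general point of a component of $\{\mu=0\}$. A base point which moves with the main part fixed passes through very general points. It therefore carries a free bubble, of degree at least two. As in Lemma 2.1, the main part has lost bounded degree and moves in a family of bounded defect.

By Lemma 3.3 the main part is as free as we wish, and its intersection with $E$, hence with $E'$, is bounded. It follows that the base points have bounded total multiplicity.

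We claim that the order of $\mu$ along the component is bounded too. Let $A$ be a union of small discs about the base points and the marked points $\lambda_0D,\lambda_0u,\infty$. Let $\mathcal H$ be the space of pairs $(p,\lambda)$ near $(p_0,\lambda_0)$ such that $\lambda\ne0$, $p$ has no base points, and the conditions at the marked points hold. Define $\mathcal H_A$ in the same way, using cone-valued functions on $A$.

Apply Lemma 2.3 to cone sprays, with $\Omega=\Omega_\lambda$ vanishing along the marked divisor. This shows that $\mathcal H$ is smooth, and it gives a map $\mathcal H_A\to\mathcal H$. That map is homotopy inverse to restriction, in the sense of germs. One homotopy contracts $\xi$ to zero. The other contracts the function $\eta$ for which $p=S(p_0,\eta)$ outside $A$. Both maps change $\mu$ by a factor close to one.

Now replace the main part by another sufficiently free curve which agrees with it, to high but bounded order, at the centres of the discs. On smaller discs the new quasimap is a unit times $S(p_0,\Omega_{\lambda_0}\chi)$ for some $\chi$. So $p\mapsto S(p,\Omega_\lambda\chi)$ identifies the old and new spaces $\mathcal H_A$.

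Such a curve exists by rational connectedness [Ko, IV.3]. Its degree can be bounded uniformly, because the interpolation conditions are open and range over a variety of finite type.

The closure of the new $\mathcal H$ has bounded degree in a space of bounded dimension. A general linear section through the limit point gives, on each local branch, an arc along which $\mu$ vanishes to an order between $1$ and some constant $\nu$.

Thus each local component of the old $\mathcal H$ contains arbitrarily small loops on which $\mu$ has winding number between $1$ and $\nu$. On our branch, every winding number is a multiple of the order of $\mu$. This proves the claim.

If every component of $\{\mu=0\}$ lay in $\{\Delta=0\}$, then $\Delta^\nu/\mu$ would be regular of negative weight. So $\Delta\ne0$ on some component. Normalize $\lambda=1$ and let $y_1$ vary. Local coordinates at a general point of the resulting divisor give the required degeneration. ∎

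The limit just constructed may have non-free components. We remove them by passing to a cover.

**Lemma 3.5.** *In this situation take $u=0$, and let $e\ge1$. After replacing $\tau$ by a power, there are an integer $r$ with $e\le r\le e\nu$ and maps $\Theta$ from a disc $|s|\le\rho$ to $Y$, depending on small parameters $(s_0,v_0,t,\tau)$ with $t$, $\tau$ and $t-s_0v_0$ non-zero, such that:*

1. *As the parameters tend to zero, $\Theta$ tends to $g_0(s^r)$ away from $s=0$.*
2. *For the parameters $(0,0,\tau,\tau)$, we have $\Theta=[p(s^r;0,\tau)]$.*
3. *As $t\to0$ with $s_0v_0\neq0$, $\Theta$ converges to a disc with a single bubble $B$. This bubble is free, is disjoint from $E$, and has projective degree at least $r$.*

*Proof.* Centre $b$ at a general value and write $p=\sum c_kz^k$. The number $\max_{k>0}(\mu_0-\mathrm{ord}_\tau c_k)/k$ is positive, with numerator at most $\nu$. Replacing $\tau$ by a power makes it an integer $r$ in the stated range.

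Then $\hat p(\zeta;b,\tau)=\tau^{-\mu_0}p(\tau^r\zeta;b,\tau)$ is holomorphic, where $\mu_0$ is the new exponent. At $\tau=0$ it is a non-constant polynomial with constant term $\hat y(b)$. Let $\gamma_b$ be its main part. For small $\rho$, the map
$$G(s,v,b)=[p(s^r;b,sv)]=[\hat p(v^{-r};b,sv)]$$
is holomorphic on $|s|,|v|\le\rho$, except at $s=v=0$. We move the curve $sv=\tau$ away from this point, to
$$(s-s_0)(v-v_0)=t.$$

On the $v$-sphere, cut along $|v|=\rho$, use the spray $\gamma_\xi(v^{-r})$ on both sides. The sheaf it generates is globally generated. It has full rank because $y(b)$ is a submersion. Apply Lemma 2.3 to
$$\Phi'=G\Big(s_0+\frac t{v-v_0},v,\xi\Big),\qquad\Psi'=[\hat p(v^{-r};\eta,\tau)].$$
Define $\Theta$ to be $G(s,v,\xi(v))$ on the part $|v|\le\rho$ of the moved curve, and $\Psi'(v,\eta(v))$ on the rest. Then 1 and 2 hold.

For $t=0$ the source is the disc $v=v_0$ together with the sphere $s=s_0$. The map on the sphere is free by Lemma 2.3. Its part $|v|\ge\rho$ contributes projective degree at least $r$. It avoids $E$ by Proposition 3.4(3); at $v=0$ this follows from Hurwitz's theorem, since $g_b\not\subset E$. ∎

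**Proposition 3.6.** *Suppose that each class of large degree has at most one component containing free curves. Then $n'=n$. Consequently the general member of a family of bounded defect and large degree is as free as we wish.*

*Proof.* Suppose that $n'<n$. By Lemma 3.2, $Y$ has free curves of unbounded degree with bounded $E\cdot f$. Proposition 3.4, with $D$ empty, and Lemma 3.5 give a free curve $B$ on $Y$ disjoint from $E$.

The map $\mathcal Y\to X$ is étale along $B$. So $B$ and its multiple covers are free in $X$, and their small deformations lie in images of fibres of $\mathcal Y$. Their components therefore contain no very free curve.

Since $b_2=1$, arbitrarily large multiples of $[B]$ are also represented by very free curves. This is a contradiction. The last assertion is Lemma 3.1. ∎

## §4. The breaking theorem

**Theorem 4.1.** *Assume that $n'=n$. Given $m$ and $e$, every component $T$ of $H(j)$ with $\deg D\le m$ and sufficiently large degree $d$ sheds a free curve of degree at least $e$. The bound on $d$ is independent of $j$.*

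*Proof.* Choose the coordinate so that $D\subset\mathbf C^*$. Let $\mathcal C$ be the closure of
$$\{(p(\lambda z),\lambda)\mid [p]\in T,\ \lambda\neq0\}$$
among pairs with $p(0)\ne0$. For $q>1$ put
$$G_q=\{P\mid (P(z^q),0)\in\mathcal C\}.$$
This set is closed and invariant under rescaling $z$.

*Step 1: $\mathcal C$ contains many cyclic covers.* We show that, given $\varepsilon>0$ and $k_0$, there is $k_1$ such that for large $d$ some $q$ satisfies
$$k_0\le d/q\le k_1,\qquad \dim\big(G_q\cap Z_d(x)\big)\ge(1-\varepsilon)d/q .$$

Take the cone in $\mathcal C$ generated by a component of $T\cap M_d(x)$. Let $\mathsf H(t)$ be its Hilbert series. Let $e_q$ be the dimension of its fixed locus under the $q$-th roots of unity. Then $e_1>d-nm$, and $e_q\le d/q$ for $q>1$ by the count preceding Lemma 2.1.

The cone lies in an affine space with weights $1,\dots,hd$, each repeated $N+1$ times, and one further weight $1$. It is a component of the zero set of equations of weight $O(d)$. Cutting by a homogeneous equation multiplies the volume by at most its weight. Hence
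$$\mathrm{vol}:=\lim_{t\to1}(1-t)^{e_1}\mathsf H(t)\le\frac{(Cd)^{(N+1)hd+1-e_1}}{((hd)!)^{N+1}}\le C_1^d\,d^{-d}.$$

On the other hand, $\mathsf H$ has a pole of order at most $e_q$ at a primitive $q$-th root of unity. To see this, choose $e_q$ homogeneous functions which cut the fixed locus down to the vertex. The coordinate ring is finite over the subring generated by these and by the coordinates of weight not divisible by $q$.

It follows that $\mathsf H\prod_q\Phi_q^{e_q}$ is an integer polynomial which does not vanish at $1$, where $\Phi_q$ is the cyclotomic polynomial. For $q>1$ we have $\log\Phi_q(1)=\Lambda(q)$, von Mangoldt's function. Therefore
$$\sum_{q>1}e_q\Lambda(q)\ge-\log\mathrm{vol}\ge d\log d-O(d).$$
Mertens' formula $\sum_{q\le y}\Lambda(q)/q=\log y+O(1)$ now gives
$$\sum_{1<q\le d}(d/q-e_q)\Lambda(q)=O(d).$$
The terms are non-negative. If no suitable $q$ existed, the sum would be at least $\varepsilon d(\log(k_1/k_0)-O(1))$. This is impossible when $k_1$ is large.

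*Step 2: the branch points can be moved.* Let $W\subset G_q$ be irreducible, with $q\geq m$. Resolve $\mathcal C$ so that the complement of the rescaled members of $T$ is a normal crossing divisor. Take a general point of a component lying over $W$ and dominating it.

Local coordinates there give a degeneration with main parts $g_b(z^q)$, in which $b$ maps submersively to $W$. The function $\lambda$ is a unit times a non-trivial monomial in $\tau$. Absorbing the unit, we may take $\lambda$ independent of $b$. Substituting a function of $z$ for $b$ then preserves the jets along the rescaled divisor $D_\lambda$.

Let $P\in W$ correspond to $b=0$. Call a polynomial $R=z^q+O(z^{q-m})$ *admissible* if it is unramified over the finite base points of $P$. The admissible polynomials form a connected set containing $z^q$.

Near each preimage of $\infty$ or of a base point, we can write $R=\varphi^q$ with $\varphi$ a local isomorphism. At $\infty$, in the coordinate $w=1/z$, we have $\varphi=w+w^{m+1}\chi(w)$. Replace a factor $w^{\deg D}$ in the second term by the equation of $D_\lambda$. This perturbs $\varphi$ slightly and makes it the identity on $D_\lambda$.

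With these choices, the curves supplied by Lemma 2.5 rescale to members of $H(j)$. They have the correct jets, and $V(-D_\lambda)$ contains the nef sheaf generated by the sprays. Being joined by a path to a member of $T$, they lie in $T$.

We apply this first to a component $W$ of $G_q$, supplied by Step 1, which dominates $X$ under evaluation at $0$. The variations of $g_b$ generate a nef sheaf of full rank, and so do their pull-backs by $R$. Take the path $g_0(z^q+c)$ and let $\tau\to0$. We find that $P(z+c)\in G_q$ for small $c$, and hence for all $c$ with $P(c)\neq0$. Thus we may take $W$ invariant under translations.

*Step 3: a cover of small defect.* Put $k=d/q$ and $l=\lceil\varepsilon k\rceil$, taking $k_0\ge1/\varepsilon$. Fix the values of members of $W$ at $l$ very general points. The remaining family has dimension at least $k-(n+1)l$.

Apply Lemma 2.2 with $a_j=\lfloor k/l\rfloor-n-1$. Some $\epsilon_j$ is at most $n+2$. We obtain an irreducible $W'\subset G_q$ whose members have at most $2n+4$ finite base points. Its main parts form a family of defect at most $n+2$ and degree at least $1/(2\varepsilon)-2n-4$. We fix $\varepsilon$ so small that this degree is large enough for what follows.

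Use Step 2 with $W'$, and put $g=g_0$ and $c=2n+2$. By Lemma 3.1, $g$ is as free as we wish. Let $D'$ be $2c+2$ times the sum of $\infty$ and the finite base points of $P$. Its degree is bounded in terms of $n$. Put $j'=g|_{D'}$, and let $T'$ be the component of $H(j')$ containing $g$.

Consider a path $(R_s,f_s)$ starting at $(z^q,g(z^q))$, with $R_s$ admissible and $f_s\in H(j'\circ R_s)$. Lemma 2.4 applies to $g_b\circ R_s$, with $c$ multiplied by the ramification index. It verifies the hypotheses of Lemma 2.5. So the path lifts to $T$. If it ends with a free bubble, then $T$ sheds a bubble of the same class.

*Step 4: construction of the path.* Apply Proposition 3.4 to $T'$, with $Y=X$ and $E=0$. Then apply Lemma 3.5, with $he\le r\le he\nu$. Since $q\ge d/k_1$ is large,
$$R=u+z^r(z^{q-r}+a)$$
is admissible for general $a$. Move $z^q$ to $R$, and then move $g$ within $T'$ to $[p(z;0,\tau)]$.

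Let $A$ be a small disc about $z=0$, with coordinate $s$ defined by $s^r=R-u$. On $A$, use the cone spray of $\Theta$. Here we lift $\Theta$ to the cone by prescribing the zeros of a linear form, so that the lift is close to $p(R;0,0)$ on $\partial A$. Outside $A$, use the cone spray of $p(R(z);0,\tau)$, with $\Omega$ vanishing along $R^*D'$.

The limiting sprays generate a nef sheaf if we take $m'\ge\kappa\nu+\deg D'$ in Proposition 3.4. So Lemma 2.3 gives a family in $H(j'\circ R)$. For the parameters $(0,0,\tau,\tau)$ it is our curve $[p(R;0,\tau)]$.

Move the parameters to $t=0$ with $s_0v_0\neq0$. The curve acquires the bubble $B$, of degree at least $e$. This is the required path. ∎

**Corollary 4.2.** *Suppose that $\mathrm{Hol}^*_\beta(S^2,X)$ is non-empty and connected for all $\beta$ of large degree. Let $\gamma$ be the class of a free curve. Then every component of $H(j)$ with bounded $\deg D$ and large degree sheds a curve of class $\gamma$.*

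*Proof.* By Proposition 3.6 and Theorem 4.1, the component sheds a bubble $B$ of large degree. Deform so that $B$ is attached at a very general point. By connectedness, $B$ deforms to a union of two free curves through that point, one of class $\gamma$. Slide both onto the main component, and smooth the other one. ∎

## §5. The theorem for Fano manifolds with $b_2=1$

Write $M_\beta=\mathrm{Hol}^*_\beta(S^2,X)$ and $\Omega_\beta=\mathrm{Map}^*_\beta(S^2,X)$.

**Theorem 5.1.** *Let $X$ be a Fano manifold with $b_2=1$, and let $x$ be very general. The following are equivalent.*

*(a) For each $i$, the inclusion $M_\beta\to\Omega_\beta$ is $i$-connected for all $\beta$ of large degree.*

*(b) $M_\beta$ is non-empty and connected for all $\beta$ of large degree.*

*(c) For all $\beta$ of large degree, exactly one irreducible component of $\mathrm{Hom}_\beta(\mathbf P^1,X)$ contains free curves.*

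The implications (a)⇒(b)⇒(c) are immediate, and (c)⇒(b) is proved in the Appendix. We assume (b) and prove (a). The limiting statement is already known.

**Theorem 5.2** ([Be], Theorem 1.3.1). *There is a very free sphere $g$ with $g(0)=g(\infty)=x$ and the following property. Let $\mathrm{st}$ attach the point $\infty$ of $g$ to the base point of a map, and smooth the node in the holomorphic case. Then inclusion induces a weak equivalence between the $\mathrm{st}$-telescopes of the spaces of based holomorphic and based continuous spheres.*

Let $\gamma=[g]$. Replacing $\mathrm{st}$ by an iterate, we may assume that $M_\gamma$ is connected. It remains to show that homotopy classes in large degree come from smaller degree.

**Proposition 5.3.** *Given $i$ and $k$, let $d=\deg\beta$ be large. Any map from a finite $i$-dimensional complex to $M_\beta$ can be deformed into*
$$M'=\{f\in M_\beta\mid f\text{ is }(k+1)\text{-free},\ f(z_1)=\dots=f(z_k)=x\},$$
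*for suitable non-zero points $z_j$ with distinct arguments.*

*Proof.* Add to the coordinates of $\pi$ suitable powers of the $nk$ Taylor coefficients of orders $1,\dots,k$ at $0$. Let $L$ be the linear subspace on which these vanish, cut further by a generic subspace of codimension $d-i-1-nk$.

Apply Lefschetz's theorem to the part of $L$ at infinity, and then rescale. Our family is moved arbitrarily close to the compact set $\Sigma$ in which $\pi^{-1}(L)$ meets the unit sphere of $Z_d(x)$. Points of $\Sigma$ lie in strata of bounded codimension. By Lemma 2.1 and Proposition 3.6, their base points have bounded multiplicity and their main parts are as free as we wish.

Put $z_0=0$, and take the other $z_j$ close to $0$. In coordinates centred at $x$, let $\theta_f$ be the polynomial of degree at most $k$ which interpolates $f$ at $z_0,\dots,z_k$. It is small when $f$ is near $\Sigma$.

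Near each point of $\Sigma$, apply Lemma 2.3 to
$$f-t\theta_f+\xi\prod(z-z_j)$$
on a disc about $0$, and to the cone spray elsewhere. This gives a small deformation, through $(k+1)$-free curves, which multiplies $\theta_f$ by $1-t$. Compose finitely many such deformations, using cut-off functions for $t$ of which at least one equals $1$ at each point. ∎

Consider the space of based curves of class $\beta$ with finitely many free bubbles attached away from $0$. It is smooth, with normal crossing boundary. Its real oriented blow-up $\mathcal N_\beta$ records an angle at each node. This is a manifold with corners whose interior is $M_\beta$, so $M_\beta\simeq\mathcal N_\beta$.

Choose a ball $U$ about $x$ and a holomorphic family of curves $s_y$ of class $\gamma$ based at $y\in U$. Let $u_1,\dots,u_k$ be points with distinct arguments. Define $D_j\subset\mathcal N_\beta$ by the following conditions:

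- $f([0,u_j])\subset U$;
- the only bubble on this segment is $s_{f(u_j)}$, attached at $u_j$ with a fixed angle.

**Proposition 5.4.** *Let $k=(i+1)^2$, let $d$ be large, and let $K$ be a finite $i$-dimensional complex. Any map $K\to M_\beta$ can be deformed in $\mathcal N_\beta$ so that, for suitable $u_j$, $K$ is covered by open sets $K_j$ mapping into $D_j$.*

*Proof.* Move $K$ into $M'$, which is smooth of dimension $d-nk$. We treat each component separately. Choose nearly equal $a_j$ with $\sum a_j=d-nk-i$. We can move $K$ into the section $M'_t$ of §2, for any small $t$. By Lemma 2.2, all leaves have large degree and $\epsilon_j\le nk+i$.

*Operations on one leaf.* Choose a smooth compactification of $M'$, with normal crossing boundary, on which the projectivized maps $\pi(p_j)$ are regular. Let $b_0$ be a limit point of $M'_t$ as $t\to0$. After extracting roots of the boundary coordinates near $b_0$, there is a monomial $t_j$ such that $p(z_j+t_jz)$ extends holomorphically, with value a leaf at $b_0$.

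Stratify the boundary compatibly with the normal crossings and with the stratifications of the leaves. Coordinates $b$ along the stratum of $b_0$, and $\tau$ across it, make this family a degeneration.

Since $L_j$ is generic, it is transverse to each stratum. So the derivative of the leaf in $b$ has rank at least $a_j-1$. The finite base points account for a bounded part of this rank. Hence the variations of the main part $g_0$ have codimension at most some $c=c(i)$ in $H^0(V_{g_0})$. Also $g_0$ is as free as we wish, by Proposition 3.6.

Fix the jets of $g_0$ modulo the $(2c+2)$-th power at each centre. By Corollary 4.2, there is a path with these jets from $g_0$ to a curve with a bubble of class $\gamma$. Lemmas 2.4 and 2.5 lift it to all curves near $b_0$, with $\varphi_s=\mathrm{id}$ and with $\xi$ vanishing at the centres.

We obtain an operation, with parameter $s_j\in[0,1]$, which is the identity for $s_j=0$ and creates a bubble near $z_j$ for $s_j=1$. It depends holomorphically on the point of $M'$. Away from $z_j$, it only substitutes $b+O(t_j)$ for $b$. In particular it preserves $f(0)=x$.

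*Combining the operations.* Near every other leaf, the modified family is an arbitrarily small perturbation of the original one when $t$ is small. Since Lemma 2.3 allows such perturbations, the operations for $j=1,\dots,k$ can be performed in succession.

To arrange their domains, cover the compact limit set by finitely many neighbourhoods for $j=1$, then for $j=2$, and so on. At each stage take the discs so small that the shifts in $b$ stay within the domains of the earlier operations. Then fix $t$.

A fine barycentric subdivision gives $i+1$ families of small contractible open sets which cover $K$, the sets in each family having disjoint closures. Index the leaves by pairs $(c_1,c_2)\in\{0,\dots,i\}^2$.

On each set of family $c_2$, apply an operation for each leaf $(c_1,c_2)$. The set lifts to the relevant root cover because it is contractible. Let the parameters $s_j$ fall to zero just outside it. After this, every point of $K$ has, for each $c_1$, a neighbourhood on which some leaf $(c_1,c_2)$ carries a bubble of class $\gamma$.

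*Moving the bubbles.* Put $u_j=\varepsilon z_j$, with $\varepsilon$ so small that all our curves map the segments $[0,u_j]$ into $U$. Choose disjoint sectors at $0$ containing the $z_j$.

Based free curves of class $\gamma$ form a smooth family over $X$. Over a Zariski open set containing $x$, it is a fibration with connected fibres. The main component of each curve meets the complement of this set in finitely many points. So a bubble near $z_j$ can be slid within its sector to $u_j$, and then deformed to $s_{f(u_j)}$ with the prescribed angle. By smoothness this can be done uniformly near any point of $K$.

Subdivide $K$ again, obtaining $i+1$ new families of sufficiently small sets. On each set of the new family $c_1$, slide a bubble whose first index is $c_1$. These motions take place in different sectors and leave the main component unchanged, so they do not interfere. ∎

*Proof of (b)⇒(a).* Let $F_\beta$ be the homotopy fibre of $M_\beta\to\Omega_\beta$. The group $\pi_1\Omega_\beta=\pi_3X$ is finitely generated, and there are finitely many classes modulo $\gamma$. So (b) and Theorem 5.2 show that $F_\beta$ is connected in large degree. Assume inductively that it is $(i-1)$-connected in large degree, where $i\ge1$.

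For a non-empty set $J$ of indices put $D_J=\bigcap_{j\in J}D_j$. Delete the bubbles at the $u_j$, $j\in J$, and rescale $z$. This shows that $D_J$ is weakly equivalent to $M_{\beta-|J|\gamma}$.

The map $D_J\to\mathcal N_\beta\simeq M_\beta\to\Omega_\beta$ is the inclusion in that smaller class, followed by the equivalence which adds the bubbles continuously. Its homotopy fibre is therefore $F_{\beta-|J|\gamma}$, which is $(i-1)$-connected. For $|J|=1$ we obtain a map $\sigma:F_{\beta-\gamma}\to F_\beta$, independent of $j$ up to homotopy.

Apply Proposition 5.4 to $K=S^i$. It shows that every element of $\pi_iF_\beta$ comes, up to free homotopy, from the homotopy colimit of the fibres of the $D_J$. The indexing poset is contractible, and these fibres are $(i-1)$-connected. So $\pi_i$ of the colimit is generated by the terms with $|J|=1$. This follows from van Kampen's theorem if $i=1$, and from the Mayer–Vietoris spectral sequence and Hurewicz's theorem if $i>1$.

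Thus $\sigma_*\pi_iF_{\beta-\gamma}$ generates $\pi_iF_\beta$ under the action of $\pi_1M_\beta$.

The same is true with $\mathrm{st}$ in place of $\sigma$. Indeed, attach $g$ to $f$ and move the base point along $g$, from the node to its position in $\mathrm{st}(f)$. Choose the path within the Zariski open set over which the spaces $M_\beta(y)$ form a fibration. This exhibits $\mathrm{st}$ as $\sigma$ followed by a monodromy self-equivalence.

Fix a large class $\beta_0$. The variety $M_{\beta_0}$ has the homotopy type of a finite complex, and $\Omega_{\beta_0}$ has finite type. So the first relative homotopy group $\pi_iF_{\beta_0}$ is finitely generated under $\pi_1M_{\beta_0}$.

By Theorem 5.2, some power of $\mathrm{st}$ kills its generators. Their images generate $\pi_iF_{\beta_0+l\gamma}$, which therefore vanishes for large $l$. Finitely many choices of $\beta_0$ account for all classes. This completes the induction. ∎

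## §6. Examples

*Example 6.1: Moduli of rank two bundles.* Let $X$ be the moduli space of stable rank two bundles with fixed determinant of degree one on a curve of genus $g\ge2$. Castravet has classified the components of the space of rational curves of degree $k$ with respect to the ample generator ([Ca1], Theorems 1.1–1.3; [Ca2], Theorem 1.3).

There is one generically unobstructed component for each $k$, and it contains free curves when $k$ is large. There is a second exactly when $g$ is even and $g-1$ divides $k$, and it too contains free curves. By Theorem 5.1, *Segal's theorem holds for $X$ if and only if $g$ is odd.*

*Example 6.2: Complete intersections in homogeneous spaces.* Let $X$ be any smooth complete intersection of dimension at least three in a homogeneous space $G/P$ with $b_2=1$. Suppose that $-K_X=\mathcal O(r)$ with $r\ge3$. Then *Segal's theorem holds for $X$.*

To verify (b), measure degrees by $\mathcal O(1)$. The based curves of degree $d$ on $G/P$ form an irreducible variety, by [KP] and the connectedness of $P$. Its closure among quasimaps is an irreducible cone.

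The equations of $X$ cut out a subcone of expected dimension $rd$. By Grothendieck's theorem [SGA2, XIII.2.1], this subcone cannot be disconnected by removing a closed set of dimension less than $rd-1$. Its points whose main part has degree $d'<d$ form a set of dimension at most
$$rd'+(d-d')\le rd-2.$$
The complement, which is the space of based curves on $X$, is therefore non-empty and connected.

## APPENDIX: $\pi_0\mathrm{Hol}^*_\beta(S^2,X)$

We prove (c)⇒(b). Attaching curves at $x$ and smoothing makes $\Pi=\coprod_\beta\pi_0M_\beta$ a commutative monoid. Monodromy of the base point acts on $\Pi$. By (c), it acts transitively on $\Pi_\beta$ in large degree.

By Proposition 3.6, every component of large degree contains very free curves. By Theorem 4.1, with $D=\{0\}$, it sheds a bubble, which can be slid to $x$. Hence $\Pi$ is finitely generated.

Let $\omega$ be the sum of a finite invariant set of generators. In large degree some element of $\Pi_\beta$ is divisible by $\omega$, so by transitivity all are. Addition of $\omega$ therefore maps $\Pi_{\beta-[\omega]}$ onto $\Pi_\beta$. These sets are finite, so the maps are eventually bijective.

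Thus, in large degree, $\Pi_\beta$ is the fibre over $\beta$ of the group homomorphism $\Pi[-\omega]\to H_2(X;\mathbf Z)$. All its fibres have the same size. The fibre over a large multiple of $[\omega]$ is the orbit of a fixed element, so that size is one. ∎
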